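\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\be}[1]{\begin{equation}\label{#1}}
\newcommand{\ee}{\end{equation}}
\newcommand{\prf}{{\bf Proof.}\ }
\newcommand{\eop}{\hfill$\Box$\vspace{1ex}}
\newcommand{\bg}{{\mathbf g}}
\newcommand{\Ex}{{\mathbb E}}

\newtheorem{thm}{\quad Theorem}
\newtheorem{lm}{\quad Lemma}
\newtheorem{cy}{\quad Corollary}
\newtheorem{prop}{\quad Proposition}
\newtheorem{que}{\quad Question}

\title{Almost free generators and the Tarski number of Thompson's group $F$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}

R.\,Thompson's group $F$ has no non-Abelian free subgroups, and OpenAI has recently proved that it is not amenable. So its Cayley graphs have positive Cheeger constants, it has a paradoxical decomposition, and its group rings fail the Ore condition. It is natural to ask how large these constants can be, how many pieces the decomposition needs, and how short an equation without non-zero solutions can be.

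We prove that, for suitable generators, the Cayley graph of $F$ expands almost as well as a tree. For every $\varepsilon>0$ there is a generating pair $\{x_0,b\}$ such that any $n$ vertices of the Cayley graph span at most $(1+\varepsilon)(n-1)$ edges. The same holds for every larger number of generators. It follows that the Tarski number of $F$ is $5$ or $6$. This is also true for the groups of Monod and Lodha--Moore, where the known upper bound was $25$. We find elements $g_i\in F$ for which the equation $(1+g_1+g_2)u=(1+g_3+g_4)v$ has only the zero solution in $K[F]$, for all fields $K$ at once. This cannot happen if both coefficients have two terms. Finally, there are epimorphisms of a free group onto $F$ along which the regular representation of $F$ converges strongly to that of the free group.

\end{abstract}

\section{Introduction}

This section fixes the notation and describes earlier work. The main result is Theorem~\ref{main}, proved in Sections~\ref{ampl} and~\ref{constr}. The last three sections contain its applications.

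\subsection{Thompson's group}
\label{thg}

An increasing homeomorphism between two intervals of the real line is called {\em dyadic} if it has finitely many pieces of the form $t\mapsto2^kt+r$, where $k\in\mathbb Z$, $r\in\mathbb Z[\frac12]$, and its breakpoints lie in $\mathbb Z[\frac12]$. Thompson's group $F$ is the group of dyadic homeomorphisms of $[0,1]$; see~\cite{CFP}. Maps are composed from right to left.

We mostly use an isomorphic model~\cite{BB05}. In it, $F$ consists of the dyadic homeomorphisms of $\mathbb R$ that are integer translations near $-\infty$ and near $+\infty$. The standard generators are
$$
x_0(t)=t-1,\qquad
x_1(t)=\begin{cases}t,&t\le0,\\ t/2,&0\le t\le2,\\ t-1,&t\ge2.\end{cases}
$$
Two facts from~\cite[Section 4]{CFP} will be needed. First, the commutator subgroup $F'$ consists of the elements with bounded support. Second, any two non-degenerate compact intervals with endpoints in $\mathbb Z[\frac12]$ are related by a dyadic homeomorphism. We also use the theorem of Brin and Squier~\cite{BS} that $F$ contains no non-Abelian free group.

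\subsection{Density of graphs. Automata}
\label{gra}

Let $\Phi_m$ be the free group on $s_1,\ldots,s_m$, where $m\ge2$. The symbols $s_i^{\pm1}$ are called {\em letters}. If $\bg=(g_1,\ldots,g_m)$ is a tuple of elements of a group $H$, then $w(\bg)$ is the value of a word $w$ on this tuple.

The graph $\Gamma(H;\bg)$ has vertex set $H$. For each $y\in H$ and each letter $s$ it has a directed edge $(y,s)$ with {\em label} $s$, going from $y$ to $s(\bg)y$. The inverse of this edge is $(s(\bg)y,s^{-1})$. When $\bg$ generates $H$, this is the Cayley graph. A pair of mutually inverse edges is a {\em geometric edge}. A path with successive labels $t_1,\ldots,t_n$ {\em reads} the word $t_n\cdots t_1$. The path is {\em reduced} if no edge is followed by its inverse, that is, if this word is reduced.

For a finite subgraph $Y$, let $|Y|$ be the number of its vertices and $e(Y)$ the number of its geometric edges. A set of vertices is identified with the subgraph it spans. Following Guba~\cite{Gu04}, we call the supremum $\delta$ of $2e(Y)/|Y|$ over non-empty $Y$ the {\em density} of the graph. The Cheeger constant equals $2m-\delta$. For an infinite $m$-generated group we have $2\le\delta\le2m$. A free basis gives $\delta=2$, and $\delta=2m$ characterizes amenability.

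The published estimates for $F$ are lower bounds. For $\{x_0,x_1\}$, Belk and Brown~\cite{BB05} obtained $\delta\ge3.5$, and Guba~\cite{Gu22b} showed that this inequality is strict. For $\{x_1,x_1x_0^{-1}\}$ he proved $\delta>3$ in~\cite{Gu21a}.
\vspace{1ex}

An {\em automaton} is a finite non-empty set $Q$ of {\em states} on which $s_1,\ldots,s_m$ act by partial injections, with $s_i^{-1}$ acting by the inverse partial injection. We view it as a graph with an edge $(q,s)$ from $q$ to $sq$ whenever $sq$ is defined. A state $q$ is {\em $\ell$-regular} if the states $wq$ are defined and pairwise distinct for all reduced words $w$ of length at most $\ell$.

\subsection{Amenability and Tarski numbers}
\label{ame}

The amenability problem for $F$ was settled in~\cite{OAI}. Kim and Lodha~\cite{KL} give a short account of the proof. We use only the statement.

\begin{prop}
\label{oai}
{\rm(OpenAI)}\ The group $F$ is not amenable.
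\end{prop}

Let $G$ be a non-amenable group generated by a finite symmetric set $T$ with $1\notin T$. By the F{\o}lner criterion, there is $h>0$ such that $\sum_{t\in T}|tS\mathbin{\triangle}S|\ge h|S|$ for all finite $S\subset G$. Applying this to level sets, we get
\be{folner}
\sum_{t\in T}\sum_{x\in G}|\mu(tx)-\mu(x)|\ge h
\ee
for every finitely supported probability measure $\mu$ on $G$.

It is known that non-amenability of any group can be made quantitatively stronger by taking more and more generators; see Thom~\cite{Th}. With a fixed number of generators this is impossible in general: there are $2$-generated non-amenable groups in which every pair of elements has spectral radius close to $1$~\cite{EGS}.
\vspace{1ex}

A {\em paradoxical decomposition} of a group $G$ consists of pairwise disjoint subsets $C_1,\ldots,C_p$, $D_1,\ldots,D_q$ and elements $c_i,d_j\in G$ such that $G=\bigcup c_iC_i=\bigcup d_jD_j$. It exists if and only if $G$ is non-amenable. The least value of $p+q$ is the {\em Tarski number} ${\cal T}(G)$. The following facts can be found in~\cite{EGS}. One always has ${\cal T}(G)\ge4$, and by a theorem of J\'onsson and Dekker equality holds exactly when $G$ has a non-Abelian free subgroup. If $H\le G$ is non-amenable, then ${\cal T}(G)\le{\cal T}(H)$. Tarski numbers of $2$-generated groups can be arbitrarily large.

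Ershov, Golan and Sapir~\cite{EGS} found the first groups with Tarski numbers $5$ and $6$. Their argument uses invariant random forests and requires a group of large cost, whereas $F$ has cost $1$. For Monod's group of piecewise projective homeomorphisms of the line~\cite{Mo} and its finitely presented subgroups from~\cite{LM}, Lodha~\cite{Lo} proved the upper bound $25$.

\subsection{Equations in group rings}
\label{ore}

Let $K$ be a field. By the results of Bartholdi and Kielak~\cite{Ba19}, Proposition~\ref{oai} implies that $K[F]$ fails the Ore condition. That is, some equation $au=bv$ has only the solution $u=v=0$. This does not tell us how simple $a$ and $b$ can be.

Guba~\cite{Gu21b,Gu22a} showed that many simple equations do have non-zero solutions. This holds for $(1-x_0)u=bv$ with arbitrary $b$. His Problem ${\cal Q}_k$ asks for a non-zero solution of $a_0u_0=\cdots=a_ku_k$, where the $a_i$ are linear combinations of elements of $A=\{x_0,x_1,x_2\}$ and $x_2=x_0^{-1}x_1x_0$. In~\cite{Gu22a} he solved ${\cal Q}_3$ by finding a finite set $S$ with $|AS|<\frac43|S|$. We will see that other triples in $F$ behave quite differently.

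\section{Cayley graphs of density close to $2$}
\label{ampl}

\begin{thm}
\label{main}
For every $m\ge2$ and every $\varepsilon>0$, the group $F$ has a generating tuple $\bg=(g_1,\ldots,g_m)$ with $g_1=x_0$ such that
\be{sparse}
e(Y)\le(1+\varepsilon)(|Y|-1)
\ee
for every non-empty finite subgraph $Y$ of $\Gamma(F;\bg)$.
\end{thm}

Thus the infimum of the densities of $m$-generator Cayley graphs of $F$ is $2$, and the supremum of their Cheeger constants is $2m-2$. These are the values for a tree. One cannot take $\varepsilon=0$, since $F$ is not free.

Brin~\cite{Br} and Akhmedov, Stein and Taback~\cite{AST} constructed generating tuples of $F$ without short relations. This gives~(\ref{sparse}) for subgraphs of bounded size only, and some amenable groups have such tuples as well. The point of Theorem~\ref{main} is that $Y$ is arbitrary.
\vspace{1ex}

We begin with a statement about arbitrary groups. Let $G$, $T$, $h$ be as in~(\ref{folner}), and put $d=|T|$. A {\em weighting} of an automaton $Q$ is a function $\xi$ from its directed edges to $T\cup\{1\}$ such that $\xi(e^{-1})=\xi(e)^{-1}$. The {\em weight} of a path $e_1,\ldots,e_n$ is $\xi(e_n)\cdots\xi(e_1)\in G$. A tuple $\bg$ in a group $H$ {\em realizes} $\xi$ if every closed path in $Q$ that reads a word $w$ with $w(\bg)=1$ has weight $1$.

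\begin{thm}
\label{amp}
For every integer $L\ge1$ there exist an integer $\ell>L$ and a number $0<\theta<1$, depending only on $L$, $d$, $h$, with the following property. Let $Q$ be an automaton with at least $(1-\theta)|Q|$ states that are $\ell$-regular. If a tuple $\bg$ in a group $H$ realizes all weightings of $Q$, then
$$
e(Y)\le\Bigl(1+\frac1L\Bigr)|Y|
$$
for every finite subgraph $Y$ of $\Gamma(H;\bg)$.
\end{thm}

The idea is to use a random weighting in which non-trivial weights are very rare. If $Y$ has too many edges, it branches at a definite rate. Then a vertex is joined by paths with trivial weights to a large number of edges with non-trivial weights, and all elements of $T$ occur on these edges about equally often. This produces an almost invariant measure on $G$.
\vspace{1ex}

\prf Choose a positive integer $N$ so large that $d\,2^{-N/2}\le1$ and
\be{choice}
2d\Bigl(2^{-N/4}+(2+2dLN)\,2^{-N/2}\Bigr)<h.
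\ee
Put $n=LN$, $\ell=n+1$ and $\theta=2^{-N/2}$. Below, ``regular'' means $\ell$-regular.

Suppose that some finite subgraph $Y$ has $e(Y)>(1+1/L)|Y|$. Take one with the least number of vertices.
\vspace{1ex}

{\em Step 1. Reduced paths in $Y$ branch often.} By minimality, every non-empty set $W$ of vertices of $Y$ is incident to more than $(1+1/L)|W|$ geometric edges of $Y$; otherwise we could delete $W$. In particular, all degrees in $Y$ are at least $2$.

Among any $L$ consecutive vertices of a reduced path in $Y$, one has degree at least $3$. Indeed, suppose they all have degree $2$, and let $W$ be the set of these vertices. It is incident to $2|W|-e(W)$ geometric edges, where $e(W)$ is counted in $Y$. If the $L$ vertices are distinct, then $e(W)\ge L-1$, so this number is at most $L+1$. If they are not distinct, then $W$ spans a connected graph with a cycle, so this number is at most $|W|$. Both cases contradict the previous paragraph.

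Let $E$ be the set of directed edges of $Y$. Consider the non-backtracking random walk on $E$. From an edge $e$ ending at a vertex $y$, it passes with equal probabilities to one of the $\deg y-1$ edges that start at $y$ and differ from $e^{-1}$. An edge starting at $y$ can be reached from exactly $\deg y-1$ edges. So the transition matrix is doubly stochastic, as is well known~\cite{AHL}.

Call a reduced path $\gamma=(e_0,\ldots,e_n)$ in $Y$ a {\em trajectory}, and let $p(\gamma)$ be the product of its $n$ transition probabilities. For every $e\in E$ we have
\be{walk}
\sum_{\gamma:\,e_0=e}p(\gamma)=1,\qquad\sum_{\gamma:\,e_n=e}p(\gamma)=1.
\ee
At least $N$ of the $n$ transitions take place at vertices of degree at least $3$. Hence
\be{small}
p(\gamma)\le2^{-N}.
\ee

{\em Step 2. Each weighting gives a measure on $G$.} Let $Z$ be the following graph. Its vertices are the pairs $(y,q)$, where $y$ is a vertex of $Y$ and $q\in Q$. It has an edge with label $s$ from $(y,q)$ to $(s(\bg)y,sq)$ whenever $(y,s)\in E$ and $sq$ is defined. There are at most $D=|E||Q|$ directed edges in $Z$.

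Fix a weighting $\xi$, and give the above edge the weight $\xi(q,s)$. A closed path in $Z$ reads a word $w$ with $w(\bg)=1$ and projects to a closed path in $Q$. Since $\bg$ realizes $\xi$, its weight is $1$. Therefore there is a function $\psi=\psi_\xi$ from the vertices of $Z$ to $G$ such that
\be{pot}
\psi(z')=t\,\psi(z)\quad\mbox{for every edge of weight $t$ from $z$ to $z'$.}
\ee

For $x\in G$ and $t\in T$ define
\begin{align*}
\mu(x)&=\frac1D\,\#\{((y,s),q)\in E\times Q:\ \psi(y,q)=x\},\\
\mu_t(x)&=\frac1{\theta D}\,\#\{\mbox{edges of $Z$ of weight $t$ that start in }\psi^{-1}(x)\}.
\end{align*}
Then $\mu$ is a probability measure. Reversing edges and using~(\ref{pot}), we see that $\mu_{t^{-1}}(tx)=\mu_t(x)$. Hence
$$
|\mu(tx)-\mu(x)|\le|\mu(tx)-\mu_{t^{-1}}(tx)|+|\mu_t(x)-\mu(x)|.
$$
Write $\|\cdot\|$ for the $\ell^1$-norm. Now~(\ref{folner}) shows that for every weighting
\be{lower}
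h\le2\sum_{t\in T}\|\mu-\mu_t\|.
\ee

{\em Step 3. A random weighting violates~{\rm(\ref{lower})}.} Choose the weights independently on the geometric edges of $Q$. An edge receives each $t\in T$ with probability $\theta$, and receives $1$ with probability $1-d\theta$. Since $T$ is symmetric, this rule does not depend on the direction of the edge. The function $\psi$ depends on $\xi$ in an uncontrolled way, but all the bounds below will be expressed in terms of the weights alone.

Fix $t\in T$. Let $\gamma$ be a trajectory starting at a vertex $y$, and let $q$ be a regular state. Then $\gamma$ lifts to a unique path in $Z$ starting at $(y,q)$. Denote by $z(\gamma,q)$ and $z'(\gamma,q)$ the initial vertices of the first and of the last edge of this lift. Put $\chi(\gamma,q)=1$ if the last edge has weight $t$, and $\chi(\gamma,q)=0$ otherwise. Let $[x]$ be the unit mass at $x\in G$. We compare $\mu$ with $\mu_t$ through two intermediate measures
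\begin{align*}
\nu&=\frac1{\theta D}\sum_{\gamma,q}p(\gamma)\chi(\gamma,q)\,[\psi(z(\gamma,q))],\\
\nu'&=\frac1{\theta D}\sum_{\gamma,q}p(\gamma)\chi(\gamma,q)\,[\psi(z'(\gamma,q))].
\end{align*}
The sums are over all trajectories and all regular states.

(a) For $e\in E$ and a regular state $q$, put
$$
X(e,q)=\frac1\theta\sum_{\gamma:\,e_0=e}p(\gamma)\chi(\gamma,q).
$$
Different trajectories in this sum read different reduced words of length $\ell$. Since $q$ is regular, the last edges of their lifts lie over different geometric edges of $Q$. So the variables $\chi(\gamma,q)$ in the sum are independent. By~(\ref{walk}) and~(\ref{small}), $X(e,q)$ has mean $1$ and variance at most
$$
\frac1\theta\sum_{\gamma:\,e_0=e}p(\gamma)^2\le\frac{2^{-N}}\theta=2^{-N/2}.
$$
The non-regular states contribute mass at most $\theta$ to $\mu$. Hence
$$
\|\mu-\nu\|\le\theta+\frac1D\sum_{e\in E}\ \sum_{q\ \rm regular}|1-X(e,q)|,
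$$
and so $\Ex\|\mu-\nu\|\le\theta+2^{-N/4}$.

(b) By~(\ref{pot}), the terms of $\nu$ and $\nu'$ indexed by $(\gamma,q)$ can differ only if $\chi(\gamma,q)=1$ and one of the first $n$ edges of the lift has a non-trivial weight. The $n+1$ edges of the lift lie over different geometric edges of $Q$. So this event has probability at most $\theta\cdot nd\theta$. Since $\sum_{\gamma,q}p(\gamma)\le D$, we get $\Ex\|\nu-\nu'\|\le2nd\theta$.

(c) Fix an edge $f$ of $Z$ lying over $e\in E$. Letters act on $Q$ injectively. So for each trajectory with last edge $e$, at most one state $q$ gives a lift with last edge $f$. By the second equality in~(\ref{walk}), the sum of $p(\gamma)$ over all lifts with last edge $f$ is at most $1$. This means that $\nu'\le\mu_t$ pointwise. The expected total mass of $\mu_t$ is at most $1$. That of $\nu'$ is the proportion of regular states, which is at least $1-\theta$. Hence $\Ex\|\nu'-\mu_t\|\le\theta$.

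Adding the three bounds, we obtain
$$
\Ex\|\mu-\mu_t\|\le2^{-N/4}+(2+2dLN)\,2^{-N/2}.
$$
Taking the expectation in~(\ref{lower}) now contradicts~(\ref{choice}).
\eop

\section{Construction of the generators}
\label{constr}

It remains to realize all weightings of a suitable automaton by one tuple in $F$. This will take place on a bounded part of the line. The next lemma shows that the rest of the line can be used to make the tuple generate $F$. A general criterion for generating $F$ is due to Golan Polak~\cite{Go}; in our case a direct argument is short.

For $n\in\mathbb Z$ put $y_n=x_0^{-n}x_1x_0^n$. This map is the identity on $(-\infty,n]$ and agrees with $x_0$ on $[n+2,\infty)$. One has $y_jy_i=y_iy_{j+1}$ for $i<j$.

\begin{lm}
\label{gen}
Suppose that $b\in F$ agrees with $y_0$ on $(-\infty,11]$, and agrees with $y_j$ on $[j-11,\infty)$ for some $j\in\mathbb Z$. Then $x_0$ and $b$ generate $F$.
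\end{lm}

\prf Put $u=x_0^{-1}x_1$ and $v=x_1$. Each of the maps $u^{\pm1}$, $v^{\pm1}$ moves points by at most $1$. The map $u$ is the identity on $[2,\infty)$, and $v$ is the identity on $(-\infty,0]$.

The subgroup $H=\langle x_0,b\rangle$ contains $U=x_0^{j-1}bx_0^{-j}$ and $V=b$. By the assumption, $U^{\pm1}=u^{\pm1}$ on $[-10,\infty)$ and $V^{\pm1}=v^{\pm1}$ on $(-\infty,10]$. We claim that
$$
VUV^{-1}U^{-1}=vuv^{-1}u^{-1}.
$$
Apply the four factors of either side to a point $t$ one after another. If $|t|\le6$, the images stay in $[-10,10]$, so both sides give the same result. If $t>6$, the images exceed the corresponding images of $6$, so they stay in $[2,\infty)$. There $U$ and $u$ are trivial, and both sides fix $t$. If $t<-6$, the images stay in $(-\infty,0]$, where $V$ and $v$ are trivial, and again both sides fix $t$. This proves the claim.

Now $vuv^{-1}u^{-1}=y_0y_1^{-1}$. Conjugating by powers of $x_0$, we see that $H$ contains the subgroup $C$ generated by all $y_iy_k^{-1}$, where $i,k\in\mathbb Z$. Clearly, $x_0$ normalizes $C$. Let $c\in C$. Its support is bounded, so for all sufficiently negative $l$ we have $y_l^{\pm1}cy_l^{\mp1}=x_0^{\pm1}cx_0^{\mp1}\in C$. For $l<0$,
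$$
y_0=(y_0y_l^{-1})\,y_l=y_l\,(y_1y_l^{-1}).
$$
The first expression gives $y_0cy_0^{-1}\in C$, and the second gives $y_0^{-1}cy_0\in C$. Thus $C$ is normal in $F$. It contains the commutator of the generators $u$, $v$, so $F'\le C\le H$. Finally, $bx_1^{-1}$ has bounded support. Hence it lies in $F'$, and $x_1\in H$.
\eop

{\bf Proof of Theorem~\ref{main}.} Let $G$ be the group of dyadic homeomorphisms of $[0,1]$, with any finite symmetric generating set $T$ not containing $1$. It is non-amenable by Proposition~\ref{oai}. Choose $L$ with $(1+1/L)^2\le1+\varepsilon$, and take $\ell$ and $\theta$ from Theorem~\ref{amp}.
\vspace{1ex}

{\em The automaton.} The terms of the lower central series of $\Phi_m$ have trivial intersection and torsion-free quotients~\cite[Chapter 5]{MKS}. So $\Phi_m$ has a free nilpotent quotient $P$, which is torsion-free, in which all reduced words of length at most $\ell$ are distinct. The group $P$ is amenable. Hence it has a finite non-empty subset $Q$ such that at least $(1-\theta)|Q|$ elements $q\in Q$ satisfy $wq\in Q$ for all words $w$ of length at most $\ell$. Left multiplication makes $Q$ an automaton, and these elements are $\ell$-regular states. Let $\Xi$ be the finite set of all weightings of $Q$.
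\vspace{1ex}

{\em The intervals.} Let $\sigma\colon P\to\mathbb Z$ be the exponent sum of $s_1$, and let $P_0$ be its kernel. Write each $q\in P$ as $s_1^{\sigma(q)}\kappa(q)$ with $\kappa(q)\in P_0$. Then $\sigma(s_1q)=\sigma(q)+1$ and $\kappa(s_1q)=\kappa(q)$. For $i\ge2$ we have
\be{coord}
\sigma(s_iq)=\sigma(q),\qquad\kappa(s_iq)=\bigl(s_1^{-\sigma(q)}s_is_1^{\sigma(q)}\bigr)\kappa(q).
\ee
Being torsion-free and nilpotent, $P_0$ has a left-invariant linear order. Order $\Xi$ arbitrarily, and order the finite set $\Xi\times\kappa(Q)$ lexicographically. For the elements $(\xi,k)$ of this set, choose pairwise disjoint closed intervals $J(\xi,k)\subset(0,1)$ of positive length, with endpoints in $\mathbb Z[\frac12]$, placed from left to right in this order. Put
$$
I(\xi,q)=J(\xi,\kappa(q))+M-\sigma(q)\qquad(\xi\in\Xi,\ q\in Q).
$$
We take the integer $M$, and then an integer $j$, so large that all these intervals lie in $(11,j-11)$.

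The intervals $I(\xi,q)$ are pairwise disjoint. Their order on the line is the lexicographic order of the triples $(-\sigma(q),\xi,\kappa(q))$. If $q,s_1q\in Q$, then $x_0$ takes $I(\xi,q)$ onto $I(\xi,s_1q)$. For $i\ge2$, formulas~(\ref{coord}) show that the partial map $I(\xi,q)\mapsto I(\xi,s_iq)$ preserves the order of the intervals.
\vspace{1ex}

{\em The generators.} We will define dyadic homeomorphisms $c_{\xi,q}\colon[0,1]\to I(\xi,q)$ and elements $g_i\in F$ such that
\be{chart}
g_i\circ c_{\xi,q}=c_{\xi,s_iq}\circ\xi(q,s_i)\qquad\mbox{whenever }q,s_iq\in Q.
\ee
Put $g_1=x_0$. The edges with label $s_1$ split $Q$ into disjoint simple paths, possibly of length zero. Choose $c_{\xi,q}$ arbitrarily at the first state of each path. Then~(\ref{chart}) with $i=1$ defines $c_{\xi,q}$ at all other states.

For $i\ge2$, we take~(\ref{chart}) as the definition of $g_i$ on the intervals $I(\xi,q)$ with $s_iq\in Q$. We also put $g_i=y_0$ on $(-\infty,11]$ and $g_i=y_j$ on $[j-11,\infty)$. The resulting partial map is increasing. Filling the finitely many gaps with dyadic homeomorphisms, we obtain $g_i\in F$. By Lemma~\ref{gen}, $g_1$ and $g_2$ already generate $F$.
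\vspace{1ex}

{\em The estimate.} Since $\xi(e^{-1})=\xi(e)^{-1}$, equality~(\ref{chart}) holds for the inverse letters too. So if a path in $Q$ starts at $q$, reads $w$ and has weight $x$ with respect to $\xi$, then
$$
w(\bg)\circ c_{\xi,q}=c_{\xi,wq}\circ x.
$$
If $wq=q$ and $w(\bg)=1$, this gives $x=1$. Thus $\bg$ realizes every weighting. By Theorem~\ref{amp}, $e(Y)\le(1+1/L)|Y|$ for all finite subgraphs $Y$.

Let $q$ be an $\ell$-regular state and $w$ a non-empty reduced word of length at most $\ell$. Then $w(\bg)$ moves $I(\xi,q)$ to a different interval, so $w(\bg)\ne1$. Hence a subgraph with $|Y|\le L$ is a forest and satisfies~(\ref{sparse}). If $|Y|>L$, then $|Y|\le(1+1/L)(|Y|-1)$, and~(\ref{sparse}) follows from the choice of $L$.
\eop

Given a lower bound for $h$, the construction is effective. The elements $g_2,\ldots,g_m$ have an enormous number of breakpoints.

The next consequence should be compared with Guba's set satisfying $|AS|<\frac43|S|$ for $A=\{x_0,x_1,x_2\}$.

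\begin{cy}
\label{doub}
For every $\varepsilon>0$ there is a generating pair $\{x_0,b\}$ of $F$ such that the triple $A=\{1,x_0,b\}$ satisfies $|AS|>\frac2{1+\varepsilon}|S|$ for all non-empty finite $S\subset F$.
\end{cy}

Indeed, $AS$ spans at least $2|S|$ geometric edges. The factor $2$ is the best possible for a triple: any triple has a right translate $\{1,g,g'\}$, and for this translate one can take $S=\{1,g,\ldots,g^n\}$.

\section{Paradoxical decompositions with six pieces}
\label{tar}

\begin{thm}
\label{tarski}
The Tarski number of $F$ is $5$ or $6$. The same is true for every group that contains $F$ and has no non-Abelian free subgroups.
\end{thm}

This applies to the group of all increasing piecewise linear homeomorphisms of an interval~\cite{BS}, to Monod's group~\cite{Mo}, and to the Lodha--Moore groups~\cite{LM}. As in~\cite{EGS}, the decomposition comes from the marriage theorem.

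\begin{lm}
\label{hall}
Let $\bg=(g_1,g_2,g_3,g_4)$ be a tuple in a group $H$. If $e(Y)\le2|Y|$ for all finite subgraphs of $\Gamma(H;\bg)$, then ${\cal T}(H)\le6$.
\end{lm}

\prf Put $A_1=\{1,g_1,g_2\}$ and $A_2=\{1,g_3,g_4\}$. For finite $S_1,S_2\subset H$, the set $Y=A_1S_1\cup A_2S_2$ spans at least $2|S_1|+2|S_2|$ geometric edges. Hence $|Y|\ge|S_1|+|S_2|$. This is Hall's condition for the family of finite sets $A_ix$ indexed by $(x,i)\in H\times\{1,2\}$. So there is an injection $f\colon H\times\{1,2\}\to H$ with $f(x,i)\in A_ix$.

For $a\in A_i$ put $D_{i,a}=\{ax: f(x,i)=ax\}$. There are at most six such sets, and they are pairwise disjoint. For each $i$ we have $H=\bigcup_{a\in A_i}a^{-1}D_{i,a}$.
\eop

{\bf Proof of Theorem~\ref{tarski}.} Theorem~\ref{main} with $m=4$, $\varepsilon=1$ and Lemma~\ref{hall} give ${\cal T}(F)\le6$. This bound passes to every group containing $F$. The value $4$ is excluded by the theorem of J\'onsson and Dekker, which applies to $F$ itself by~\cite{BS}.
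\eop

The upper bound comes from a general property of restricted wreath products.

\begin{thm}
\label{wreath}
Let $G$ be any non-amenable group. Put $W_0=G$ and $W_{r+1}=W_r\wr\mathbb Z$. Then ${\cal T}(W_r)\le6$ for all large $r$. In particular, if $G$ contains a copy of $G\wr\mathbb Z$, then ${\cal T}(G)\le6$.
\end{thm}

\prf The second statement follows from the first, because in that case $G$ contains every $W_r$. To prove the first, we may replace $G$ by a finitely generated non-amenable subgroup. Take $m=4$, $L=1$, and choose $P$, $Q$, $\Xi$ as in Section~\ref{constr}. The direct power $C=G^\Xi$ embeds into $W_1$.

The group $P$ has a finite subnormal series with infinite cyclic factors. By induction on the length $r$ of such a series, we define a group $W(P)\le W_{r+1}$ acting on $C\times P$ with the following property. For every $s\in P$, every finite $B\subset P$ and every function $c\colon B\to C$, some element of $W(P)$ takes $(x,q)$ to $(c(q)x,sq)$ for all $x\in C$, $q\in B$.

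For trivial $P$ we let $W(P)=C$ act by left multiplication. Otherwise $P=\bigsqcup_{j\in\mathbb Z}\tau^jP_1$, where $P_1$ is the next term of the series. We let $W(P)=W(P_1)\wr\mathbb Z$ act on $C\times P=(C\times P_1)\times\mathbb Z$ in the usual way. If $s\in\tau^kP_1$, then $s\tau^j=\tau^{j+k}p_j$ with $p_j\in P_1$. For each of the finitely many cosets $\tau^jP_1$ that meet $B$, apply the inductive assumption to $p_j$. Combining these elements with the shift by $k$ gives the required element.

Applying this property to the letters $s_i$, we find $g_i\in W(P)$ such that
$$
g_i(x,q)=\bigl((\xi(q,s_i))_{\xi\in\Xi}\cdot x,\ s_iq\bigr)\qquad\mbox{whenever }q,s_iq\in Q.
$$
This tuple realizes all weightings of $Q$. It remains to apply Theorem~\ref{amp} and Lemma~\ref{hall}.
\eop

\section{Equations with three-term coefficients}
\label{eqs}

The absence of free subgroups forces the shortest equations over $K[F]$ to have solutions. We include the standard counting argument.

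\begin{lm}
\label{binom}
If each of $a,b\in K[F]$ has at most two terms, then $au=bv$ has a non-zero solution.
\end{lm}

\prf After multiplying on the right by group elements, we may assume that $a$ and $b$ are supported on $\{1,g_1\}$ and $\{1,g_2\}$, where $g_1,g_2\ne1$. The Cayley graph of $\langle g_1,g_2\rangle$ is infinite, and by~\cite{BS} it has a cycle. Two disjoint translates of this cycle joined by a shortest path form a subgraph $Y$ with $e(Y)>|Y|$. Let $u$ be supported on the initial vertices of the edges of $Y$ with label $s_1$, and $v$ on those of the edges with label $s_2$. Then $au=bv$ is a homogeneous system of $|Y|$ linear equations in $e(Y)$ unknowns.
\eop

With three terms the Ore condition already fails, and the supports can be chosen independently of the field and the coefficients.

\begin{thm}
\label{trinom}
For every $n\ge2$ there are $g_1,\ldots,g_{2n}\in F$ with the following property. For any field $K$ and any non-zero $\alpha_i,\beta_i,\gamma_i\in K$, the equation
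$$
\sum_{i=1}^n(\alpha_i+\beta_ig_{2i-1}+\gamma_ig_{2i})\,u_i=0
$$
has only the zero solution in $K[F]$. For $n=2$ this includes the equation $(1+g_1+g_2)u=(1+g_3+g_4)v$.
\end{thm}

\prf Apply Theorem~\ref{main} with $m=2n$ and $\varepsilon=\frac13$. Suppose there is a non-zero solution. Let $S_i$ be the support of $u_i$, and put
$$
s=\sum_i|S_i|>0,\qquad Y=\bigcup_i\{1,g_{2i-1},g_{2i}\}S_i.
$$
Expanding the left-hand side gives $3s$ terms with non-zero coefficients. They all cancel, so each element of $Y$ occurs at least twice. Hence $|Y|\le\frac32s$. But then $e(Y)\ge2s\ge\frac43|Y|$, contrary to~(\ref{sparse}).
\eop

Problem ${\cal Q}_k$ makes sense for any triple of elements of $F$. For $k=1$ it always has a solution. Indeed, two linearly independent combinations of three elements span a plane with a basis of two-term combinations, so Lemma~\ref{binom} applies. For Guba's triple there are solutions for $k\le3$. For a suitable generating triple they disappear already at $k=2$.

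\begin{thm}
\label{q2}
There is a generating pair $\{x_0,b\}$ of $F$ such that the system
$$
(1+x_0+b)\,u_1=(1+2x_0+8b)\,u_2=(1+3x_0+27b)\,u_3
$$
has only the zero solution in $K[F]$ for every field $K$ of characteristic $0$.
\end{thm}

\prf Take $b$ from Corollary~\ref{doub} with $\varepsilon=\frac19$. Then $|AS|>\frac95|S|$ for every non-empty finite $S$, where $A=\{1,x_0,b\}$. Put $(a_0,a_1,a_2)=(1,x_0,b)$ and $(n_0,n_1,n_2)=(0,1,3)$. The six differences $n_j-n_l$ with $j\ne l$ are distinct and non-zero.

Suppose there is a non-zero solution. Let $w$ be the common value of the three products, and let $S$ be the union of the supports of $u_1,u_2,u_3$. Comparing the coefficients of $z\in AS$, we get
\be{coef}
\sum_{a_jy=z}\lambda^{n_j}u_\lambda(y)=w(z)\qquad(\lambda=1,2,3).
\ee
Call $z$ {\em simple} or {\em double} if it has exactly one or exactly two representations $a_jy$ with $y\in S$. Let $p_1$ and $p_2$ be the numbers of such elements.

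Call $y\in S$ {\em marked} if $a_ly$ is simple for some $l$. In this case~(\ref{coef}) gives $u_\lambda(y)=c\lambda^{-n_l}$ for $\lambda=1,2,3$, with $c\ne0$. This determines $l$, so there are exactly $p_1$ marked elements.

Suppose that $z=a_jy=a_{j'}y'$ is double, with $j\ne j'$, and that $y$, $y'$ are marked with indices $l$, $l'$. Then $l\ne j$ and $l'\ne j'$, and~(\ref{coef}) becomes
$$
c\lambda^{n_j-n_l}+c'\lambda^{n_{j'}-n_{l'}}=w(z)\qquad(\lambda=1,2,3)
$$
with $c,c'\ne0$. By Descartes' rule of signs, a non-zero real Laurent polynomial with at most three terms has at most two positive roots. So three distinct powers of $\lambda$ are linearly independent over $\mathbb Q$ as functions on $\{1,2,3\}$, and hence over $K$. This is a contradiction. Thus every double element lies in $Ay$ for some unmarked $y\in S$, which gives $p_2\le3(|S|-p_1)$.

There are $3|S|$ representations in total. Therefore $p_1+2p_2\le3|S|$ and $3|AS|\le3|S|+2p_1+p_2$. Now
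$$
2p_1+p_2=\frac35(3p_1+p_2)+\frac15(p_1+2p_2)\le\frac{12}5|S|.
$$
So $|AS|\le\frac95|S|$, contrary to the choice of $b$.
\eop

These results do not decide Problem ${\cal Q}_k$ for Guba's own triple when $k\ge4$. They also leave one case between Lemma~\ref{binom} and Theorem~\ref{trinom}, which we could not settle.

\begin{que}
\label{five}
Is the Tarski number of $F$ equal to $5$ or to $6$? Are there $a,b\in K[F]$ with two and three terms, respectively, such that $au=bv$ has only the zero solution?
\end{que}

If such $a$ and $b$ exist, then counting unknowns shows that their supports satisfy Hall's condition from the proof of Lemma~\ref{hall}. In that case ${\cal T}(F)=5$. By Guba's theorem~\cite{Gu22a}, $a$ cannot be $1-x_0$.

\section{Norms in the regular representation}
\label{norms}

Theorem~\ref{main} can be restated in terms of edge colourings.

\begin{cy}
\label{col}
For all $m,k\ge2$ there is a generating $m$-tuple $\bg$ of $F$ and a colouring of the geometric edges of $\Gamma(F;\bg)$ with $k$ colours such that every cycle contains all $k$ colours.
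\end{cy}

\prf Take $\varepsilon=1/(k-1)$. By the theorem of Nash-Williams~\cite{NW}, the edges of a finite multigraph can be split into $k$ forests provided that any $n\ge1$ vertices span at most $k(n-1)$ edges. In a finite subgraph of $\Gamma(F;\bg)$, replace each geometric edge by $k-1$ parallel copies. By~(\ref{sparse}), the theorem applies to the resulting multigraph.

The copies of an edge lie in different forests, so exactly one forest contains none of them. Use the number of this forest as the colour of the edge. Then deleting any one colour leaves a forest. By compactness, the whole Cayley graph has a colouring with this property.
\eop

Let $\lambda_H$ denote the left regular representation of a group $H$ on $\ell^2(H)$.

\begin{thm}
\label{strong}
For every $m\ge2$ there are epimorphisms $\pi_k\colon\Phi_m\to F$ $(k\ge2)$ such that
\be{norm}
\Bigl\|\sum_wz_w\otimes\lambda_F(\pi_k(w))\Bigr\|\le\Bigl\|\sum_wz_w\otimes\lambda_{\Phi_m}(w)\Bigr\|+\frac1k\sum_w|w|\,\|z_w\|
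\ee
for every finitely supported family $(z_w)_{w\in\Phi_m}$ of bounded operators on a Hilbert space. Here $|w|$ is the length of the reduced word $w$. As $k\to\infty$, the left-hand side tends to the first term on the right.
\end{thm}

\prf Put $\pi_k(w)=w(\bg)$, where $\bg$ is taken from Corollary~\ref{col}. For a colour $i$ and a reduced word $w$, define an operator $R_i(w)$ on $\ell^2(F)$ as follows. It takes the basis vector $y$ to $\pi_k(w)y$ if the path that starts at $y$ and reads $w$ avoids the colour $i$. Otherwise it takes $y$ to $0$.

After the colour $i$ is deleted, each component of the Cayley graph is a tree. It is isomorphic, with its labels, to a subtree of the Cayley graph of $\Phi_m$. A reduced path between two vertices of a subtree stays in that subtree. So on each component, $R_i(w)$ is the compression of $\lambda_{\Phi_m}(w)$ to the corresponding subtree. It follows that
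$$
\Bigl\|\sum_wz_w\otimes R_i(w)\Bigr\|\le\Bigl\|\sum_wz_w\otimes\lambda_{\Phi_m}(w)\Bigr\|.
$$
A path that reads $w$ contains at most $|w|$ colours. Hence $\lambda_F(\pi_k(w))-\frac1k\sum_iR_i(w)$ is the product of a unitary operator and a diagonal operator with entries in $[0,|w|/k]$. Averaging over $i$ gives~(\ref{norm}).

Every cycle has length at least $k$. So $\pi_k$ is injective on any given finite subset of $\Phi_m$ when $k$ is large. Testing on finitely supported vectors shows that the lower limit of the left-hand side of~(\ref{norm}) is at least the first term on the right.
\eop

In other words, the representations $\lambda_F\circ\pi_k$ converge strongly to $\lambda_{\Phi_m}$. A related form of asymptotic freeness is the selflessness of the reduced $C^*$-algebra of $F$, proved by Bruce and Geffen~\cite{BG}. It concerns general elements of that algebra, whereas here the asymptotically free unitaries are generators of the group.

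By Kesten's formula~\cite{Ke}, the simple random walk on $\Phi_2$ has spectral radius $\sqrt3/2$, and this is the least possible value for a group with two generators. Inequality~(\ref{norm}) gives a generating pair of $F$ with spectral radius at most $\sqrt3/2+1/k$. So the infimum of the spectral radius over all generating pairs of $F$ is exactly $\sqrt3/2$.

\end{document}
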